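# Every hypersurface is contained in a free divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buchweitz and Conca asked whether every reduced (homogeneous) polynomial divides a free divisor. We prove that it does, in any number of variables over any field of characteristic zero, with an explicit degree bound in the homogeneous case. We prove the same existence statement for formal and convergent power series. We also show that every reduced divisor on a smooth projective variety lies in one whose logarithmic cotangent sheaf is a direct sum of ample line bundles.

## 1. Introduction

Let $K$ be a field of characteristic zero. For a nonzero polynomial or power series $g$ in $n$ variables, $\operatorname{Der}(-\log g)$ denotes the module of *logarithmic* vector fields, those $\xi$ with $\xi(g)\in(g)$. A reduced $g$ is a *free divisor* if there are $n$ logarithmic fields whose coefficient matrix has determinant $g$, up to a unit. By Saito's criterion [Sa], this is equivalent to freeness of $\operatorname{Der}(-\log g)$.

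Buchweitz and Conca gave several constructions of free divisors, which led them to the following question [BC, Question 7.1].

> Let $f$ be a (homogeneous) reduced polynomial. Does there exist a free divisor $g$ such that $f$ divides $g$?

### Previous results

The constructions of [BC] give a positive answer for homogeneous binomials, quadrics, Brieskorn–Pham polynomials, and sums of two weighted homogeneous free divisors in disjoint variables. In the other direction, [BC, Theorem 7.2] shows that a smooth form of degree $>2$ in $n>2$ variables never becomes free on multiplication by $n$ independent linear forms.

Mond and Schulze [MS] found free divisors containing the images of stable corank-one map germs $(\mathbb C^n,0)\to(\mathbb C^{n+1},0)$. Damon and Pike [DP] did so for certain determinantal hypersurfaces.

For projective plane curves, Vallès [Va] and Dimca [Di] obtained free curves from pencils under quasihomogeneity assumptions. Dimca, Ilardi, Pokora and Sticlaru [DIPS, Theorem 1.11] added to a curve all non-transverse lines through an outside point. They proved that the union is free if its singularities are quasihomogeneous, which covers all curves with only double points. Their conjecture that supersolvable curves are free would have covered all plane curves, but it is false [DS, Remark 3.11].

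A freeness criterion for pencils without quasihomogeneity is given in [DG+], and further families in higher dimension appear in [DM, MN]. I know of no earlier result covering all plane curves, or all smooth surfaces in $\mathbb P^3$.

### New results

We answer the question with no restriction on dimension or singularities.

**Theorem A.** *Every reduced $f\in K[x_1,\dots,x_n]$ divides a free divisor in the same ring. If $f$ is homogeneous of degree $d\ge1$, it divides a homogeneous free divisor of degree at most $(27d)^{2(n-1)!-1}$.*

**Theorem B.** *Every reduced element of $K[[x_1,\dots,x_n]]$ or $\mathbb C\{x_1,\dots,x_n\}$ divides a free divisor in the same ring.*

**Theorem C.** *Let $X$ be a smooth connected projective $K$-variety of dimension $m\ge2$. Let $H$ be an ample line bundle, $D$ a reduced effective divisor, and $N\ge1$. There are a reduced divisor $E\ge D$ and integers $a_1,\dots,a_m\ge N$ such that*
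$$\Omega^1_X(\log E):=T_X(-\log E)^\vee\cong(\omega_X\otimes H^{a_1})\oplus H^{a_2}\oplus\dots\oplus H^{a_m}.$$

For large $N$, all summands in Theorem C are ample. The bound in Theorem A is polynomial in $d$ for fixed $n$; we do not claim that it is sharp.

### Method

The free divisor has the form $h(f,\varphi_2,\dots,\varphi_{n-1})$, where $h$ is a free divisor in $n-1$ variables obtained by induction. The chain rule of [MS] and [BC, Theorem 4.1] requires the product of the substituted functions to be free already. We instead use the lifting principle of Buchweitz and Pike [BP], so we must lift the logarithmic fields of $h$ along $\varphi=(f,\varphi_2,\dots,\varphi_{n-1})$.

The singularities of $f$ obstruct such lifts. The new step is to take the $\varphi_i$ general in the Jacobian ideal of $f$, so that $\varphi$ contracts the singular locus of $f$ to a point. Adding components to $h$ then forces its logarithmic fields, apart from multiples of the Euler field, to vanish to high order at that point. This kills the obstruction. For power series, a further argument is needed to ensure that the other critical values lie in a hypersurface.

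## 2. Preliminaries

The ring $A$ will be of one of two kinds.

* **Algebraic case:** a smooth $K$-domain with elements $x_1,\dots,x_n$ whose differentials form a basis of $\Omega_{A/K}$.
* **Power series case:** $K[[x_1,\dots,x_n]]$, or $\mathbb C\{x_1,\dots,x_n\}$ with $K=\mathbb C$.

Derivations are $K$-linear. We write $\partial_j$ for the partial derivatives, $\nabla$ for the gradient row, and $\kappa(P)$ for the residue field at a prime $P$. We use two standard facts.

**(F1)** *A derivation $\delta$ from $A$ to an $A$-module, assumed finitely generated in the power series case, satisfies $\delta(a)=\sum_j\partial_j(a)\,\delta(x_j)$.*

The algebraic case is clear. For power series, the difference of the two sides kills polynomials, so it vanishes by Krull's intersection theorem.

**(F2)** *Let $C$ be a localization of $A[s_1,\dots,s_r]$, $r\ge0$, and let $\mathfrak q\subset C$ be a prime of height $c$. There are $a_1,\dots,a_c\in\mathfrak q$ and derivations $\delta_1,\dots,\delta_c$ of $C$ with $\det(\delta_ia_j)\notin\mathfrak q$.*

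Thus the $a_j$ are regular parameters of $C_{\mathfrak q}$, and derivations span the dual of $\mathfrak qC_{\mathfrak q}/\mathfrak q^2C_{\mathfrak q}$.

In the algebraic case, (F2) is the Jacobian criterion. If $C=A$ is a power series ring, choose coordinates making $A/\mathfrak q$ a finite extension of the power series ring in the first $n-c$ variables. The minimal polynomials of the other $c$ variables are separable and serve as the $a_j$. Finally, (F2) passes from $C$ to $C[s]$. Indeed, a prime $\mathfrak q$ over $\mathfrak p$ either equals $\mathfrak pC[s]$ or has height one greater. In the second case, adjoin $\partial/\partial s$ and an element of $\mathfrak q$ generating $\mathfrak q\,\kappa(\mathfrak p)[s]$.

We define free divisors in $A$ by the determinant condition of §1. Fields satisfying that condition form a basis of $\operatorname{Der}(-\log g)$. To see this, note that $\nabla g$ is nonzero modulo each minimal prime of $g$, by (F2). Hence $g$ divides the determinant of any $n$ logarithmic fields, and Cramer's rule applies.

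In a polynomial or power series ring, a field is logarithmic for $g$ exactly when it is logarithmic for every irreducible factor of $g$. In particular, $\operatorname{Der}(-\log g)=\operatorname{Der}(-\log g_{\rm red})$.

## 3. A chain rule

Let $n=m+1$ with $m\ge2$. In the algebraic case put $B=K[y_1,\dots,y_m]$. In the power series case, let $B$ be the power series ring of the same kind as $A$ in $y_1,\dots,y_m$.

Fix $\varphi_1,\dots,\varphi_m\in A$, nonunits in the power series case. They define a homomorphism $B\to A$, $b\mapsto b(\varphi)$. We use the following notation.

* $M=(\partial_j\varphi_i)$ is the $m\times n$ Jacobian matrix, and $T=\operatorname{coker}(M:A^n\to A^m)$.
* $\theta\in A^n$ is the column of signed maximal minors, so that $\det\binom vM=v\theta$ for every row $v$.
* $I$ is the ideal generated by these minors. Thus $IT=0$ and $\operatorname{Supp}T=V(I)$.

We identify vector fields with their coefficient columns. A field $\eta\in\operatorname{Der}B$ *lifts* to $\xi\in\operatorname{Der}A$ if $M\xi=\eta(\varphi)$. A lift exists exactly when the class of $\eta(\varphi)$ in $T$ is zero.

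The next lemma is essentially the theorem of Buchweitz and Pike [BP] in relative dimension one. We include a proof for our rings.

**Lemma 1.** *Assume $\operatorname{ht}I\ge2$.*

1. *We have $\ker M=A\theta$. The associated primes of $T$ are the minimal primes of $I$, and they all have height two.*
2. *Let $h\in B$ be a free divisor with logarithmic basis $\eta_1,\dots,\eta_m$, and suppose each $\eta_i$ lifts to a field $\xi_i$. Then $h(\varphi)$ is a free divisor with logarithmic basis $\theta,\xi_1,\dots,\xi_m$.*

*Proof.* (1) The kernel has rank one and contains $\theta$. Since $A$ is normal and $\operatorname{ht}I\ge2$, it equals $A\theta$. So $T$ has projective dimension at most two. By the Auslander–Buchsbaum formula, its associated primes have height at most two. They contain $I$, which proves the claim.

(2) We first show that $h(\varphi)$ is nonzero and reduced. Otherwise $h(\varphi)\in P^2A_P$ for some prime $P$ of height one, and so
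$$(\nabla h)(\varphi)\,M\equiv0\pmod P.$$
The matrix $M$ has rank $m$ modulo $P$. Hence the contraction $Q\subset B$ of $P$ contains $h$ and all its partial derivatives. Since $h$ is reduced, (F2) gives $\operatorname{ht}Q\ge2$.

By (F2) again, there are $b_1,b_2\in Q$ with independent gradients modulo $Q$. Then $b_1(\varphi),b_2(\varphi)\in P$ have independent gradients modulo $P$. This is impossible, because $PA_P/P^2A_P$ is one-dimensional.

The fields are logarithmic, since $\theta(h(\varphi))=0$ and $\xi_i(h(\varphi))=(\eta_ih)(\varphi)$. Choose a row $v$ with $v\theta\ne0$. Then
$$\binom vM\,(\theta\mid\xi_1\cdots\xi_m)=\begin{pmatrix}v\theta&*\\0&(\eta_1\cdots\eta_m)(\varphi)\end{pmatrix}.$$
Taking determinants and cancelling $v\theta$ shows that $\det(\theta\mid\xi_1\cdots\xi_m)$ is a unit times $h(\varphi)$. ∎

Next we constrain logarithmic fields by adding components. Write $\varepsilon=\sum y_i\,\partial/\partial y_i$. Part (1) below is a classical observation of Seidenberg.

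**Lemma 2.** *Let $N\ge1$.*

1. *If $Q$ is a minimal prime of $(b_1,\dots,b_c)\subset B$, with all $b_i\ne0$, then every $\eta\in\operatorname{Der}(-\log b_1\cdots b_c)$ satisfies $\eta(Q)\subset Q$.*
2. *For $\Phi_N=y_1^{N+1}+\dots+y_m^{N+1}$,*
$$\operatorname{Der}(-\log\Phi_N)\subset B\varepsilon+(y_1,\dots,y_m)^N\operatorname{Der}B.$$
3. *For $\Gamma_N=y_1y_2(y_1^N-y_2^N)\prod_{i=1}^m(y_iy_1^N-y_2^N)$,*
$$\operatorname{Der}(-\log\Gamma_N)\subset(y_1,y_2)^N\operatorname{Der}B.$$

*Proof.* (1) The field $\eta$ preserves $\mathfrak b=(b_1,\dots,b_c)B_Q$. Given $a\in Q$, choose $k\ge1$ with $a^k\in\mathfrak b$. Then $\eta^k(a^k)\in\mathfrak b$, while $\eta^k(a^k)\equiv k!\,\eta(a)^k\pmod a$. Hence $\eta(a)\in Q$.

(2) After subtracting a multiple of $\varepsilon$, a logarithmic field kills $\Phi_N$. Its coefficients then form a syzygy of the regular sequence $y_1^N,\dots,y_m^N$. They therefore lie in the ideal generated by that sequence.

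(3) Write $\eta(y_1)=\alpha y_1$ and $\eta(y_2)=\beta y_2$. For $u\in\{1,y_1,\dots,y_m\}$, put $G_u=uy_1^N-y_2^N$. Then $G_u$ divides
$$\eta(G_u)-N\beta G_u=\bigl(\eta(u)+N(\alpha-\beta)u\bigr)y_1^N.$$
As $G_u$ is coprime to $y_1$, we get
$$\eta(u)+N(\alpha-\beta)u\in(G_u)\subset(y_1,y_2)^N.$$
Taking $u=1$ gives $\alpha-\beta\in(y_1,y_2)^N$. Taking $u=y_i$ then gives $\eta(y_i)\in(y_1,y_2)^N$. ∎

We apply these lemmas in two situations.

* **Graded situation:** $A$ is algebraic and $\mathbb Z$-graded, and the $\varphi_i$ are homogeneous of the same degree $d>0$. Put $\mathfrak a=(y_1,\dots,y_m)$.
* **Local situation:** $A$ is a power series ring. Put $\mathfrak a=(y_1,y_2)$.

**Theorem 3 (chain rule).** *Assume $\operatorname{ht}I\ge2$. Suppose that every minimal prime $P$ of $I$ with $\mathfrak aA\not\subset P$ satisfies the following:*

* *$IA_P=PA_P$;*
* *in the local situation, $A/P$ is a finite $B$-module.*

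*Then there is a reduced multiple $\Delta\in B$ of $y_1$, homogeneous in the graded situation, such that every field in $\operatorname{Der}(-\log\Delta)$ lifts. Consequently, if $h$ is a free divisor divisible by $\Delta$, then $h(\varphi)$ is a free divisor divisible by $\varphi_1$.*

No condition is imposed at the minimal primes that contain $\mathfrak aA$.

*Proof.* Choose $N\ge1$ with $P^NA_P\subset IA_P$ for all minimal primes $P$ of $I$. For each such $P$ not containing $\mathfrak aA$, let $Q_P\subset B$ be its contraction. Choose nonzero elements $b_{P,1},\dots,b_{P,c_P}$ generating an ideal of which $Q_P$ is a minimal prime.

In the graded situation, $I$ is a Fitting ideal of the graded module $\Omega_{A/B}$. So $I$, $P$ and $Q_P$ are homogeneous, and we take the $b_{P,i}$ homogeneous. Put
$$\Delta=\Bigl(y_1\,\Psi\prod_{P,i}b_{P,i}\Bigr)_{\rm red},\tag{1}$$
where $\Psi=\Phi_N$ in the graded situation and $\Psi=\Gamma_N$ in the local one.

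Let $\eta\in\operatorname{Der}(-\log\Delta)$. In the graded situation, $\varepsilon$ is logarithmic for $\Delta$ and lifts to $1/d$ times the grading derivation of $A$. So in both situations, Lemma 2 allows us to assume $\eta\in\mathfrak a^N\operatorname{Der}B$.

By Lemma 1(1), it suffices to show that $\eta(\varphi)$ vanishes in $T_P$ for each minimal prime $P$ of $I$. If $P\supset\mathfrak aA$, this follows from $\mathfrak a^NT_P\subset IT_P=0$.

Otherwise $IA_P=PA_P$, so $T_P$ is the cokernel of $M$ over $\kappa(P)$. By Lemma 2(1), $\eta$ induces a derivation of $\kappa(Q_P)$. In characteristic zero this extends to a derivation $\delta$ of $\kappa(P)$.

In the local situation, let $w_1,\dots,w_k$ generate $A/P$ over $B$. Then $\delta(A/P)$ lies in the $A$-module generated by $1,\delta w_1,\dots,\delta w_k$. Thus (F1) applies in both situations. It gives, in $\kappa(P)$,
$$(\eta y_i)(\varphi)=\delta(\varphi_i)=\sum_j\partial_j\varphi_i\cdot\delta(x_j).$$
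So $\eta(\varphi)$ lies in the column space of $M$ over $\kappa(P)$, as required. The last assertion follows from Lemma 1(2). ∎

## 4. Transversality

We need a statement of Bertini–Kleiman type that also holds over power series rings.

Let $S$ be an open subscheme of some $\operatorname{Spec}A[s_1,\dots,s_k]$. Call a closed subscheme $Z\subset S$ *$c$-reduced* if it has codimension at least $c$ and $\mathcal O_{Z,q}$ is a field whenever $q\in Z$ has codimension $c$ in $S$. The empty subscheme is allowed. Both "codimension at least $c$" and "$c$-reduced" are preserved by smooth pullback.

We say that a property holds for *general* $v\in K^r$ if it holds whenever $v_1,\dots,v_r$ are chosen successively, each outside a finite set depending on the earlier choices. Finitely many such properties can be satisfied at once.

**Lemma 4.** *Let $\Lambda$ be an $\ell\times r$ matrix of regular functions on $S$ that has rank $\ell$ everywhere. Let $\Sigma\subset S\times\mathbb A^\ell$ be a closed subscheme of codimension at least $c$. For general $v\in K^r$, the inverse image of $\Sigma$ under $q\mapsto(q,\Lambda(q)v)$ has codimension at least $c$ in $S$. If $\Sigma$ is $c$-reduced, so is this inverse image.*

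*Proof.* The map $S\times\mathbb A^r\to S\times\mathbb A^\ell$ defined by $\Lambda$ is smooth. We pull $\Sigma$ back and specialize the $r$ coordinates one at a time. It thus suffices to show that either property passes from $Z\subset S\times\mathbb A^1$ to $Z_\lambda=Z\cap\{s=\lambda\}\subset S$ for all but finitely many $\lambda\in K$. Here $s$ is the coordinate on $\mathbb A^1$.

Discard the finitely many $\lambda$ for which $s-\lambda$ vanishes on a component of $Z$. Every point of $Z_\lambda$ then has codimension at least $c+1$ in $S\times\mathbb A^1$, hence at least $c$ in $S$. This proves the first assertion.

Now let $Z$ be $c$-reduced. By (F2), each of its finitely many points of codimension $c$ has an affine neighbourhood $\operatorname{Spec}C$ with the following properties:

* on it, $Z=\operatorname{Spec}\bar C$ for a domain $\bar C=C/(a_1,\dots,a_c)$;
* there are derivations $\delta_i$ of $C$ such that $(\delta_ia_j)$ is the identity matrix.

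In particular, $\bar C$ is regular. The part of $Z$ outside these neighbourhoods has codimension at least $c+1$. It has only finitely many points of codimension exactly $c+1$, and we discard those $\lambda$ for which $Z_\lambda$ contains one of them.

Fix one of the rings $\bar C$. Call a height-one prime $\mathfrak q\subset\bar C$ *bad* if $0\ne s-\lambda\in\mathfrak q^2\bar C_{\mathfrak q}$ for some $\lambda\in K$. It remains to show that there are only finitely many bad primes.

Suppose $\mathfrak q$ is bad. Write $\mathfrak q$ also for its preimage in $C$, and let $\pi\in C$ map to a uniformizer of $\bar C_{\mathfrak q}$. By (F2), there is a derivation $\delta$ of $C$ with $\delta a_i\in\mathfrak q$ for all $i$ and $\delta\pi\notin\mathfrak q$. Replace $\delta$ by $\delta-\sum(\delta a_i)\delta_i$. It now kills the $a_i$, so it acts on $\bar C$, and still $\delta\pi\notin\mathfrak q$.

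If $s-\lambda$ has valuation $e\ge2$ at $\mathfrak q$, then $\delta s$ has valuation $e-1$, because the characteristic is zero. Hence $\delta s\ne0$ in $\bar C$. By the Leibniz rule, $\delta s$ belongs to every bad prime. So there are only finitely many. ∎

**Lemma 5.** *Let $n\ge3$, let $F\in A$, and let $U\subset\operatorname{Spec}A$ be open. Suppose that at each point of $U$, either $\nabla F\ne0$, or locally $F=ab$ with $a,b$ vanishing at the point and having independent gradients there. Let $p$ be an $(n-2)\times n$ matrix of indeterminates. Then the maximal minors of $\binom{\nabla F}{p}$ define a $2$-reduced subscheme of $U\times\mathbb A^{(n-2)n}$.*

*Proof.* Where $\nabla F\ne0$, column operations locally turn the ideal into that of the maximal minors of a generic $(n-2)\times(n-1)$ matrix. These minors define an integral variety of codimension two.

Near any other point, $\nabla F=a\nabla b+b\nabla a$ vanishes exactly on the regular codimension-two scheme $V(a,b)$. At a generic point of $V(a,b)\times\mathbb A^{(n-2)n}$, the rows $\nabla a,\nabla b$ and the rows of $p$ form a basis. There the minors generate $(a,b)$, which is the maximal ideal. ∎

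## 5. Proof of Theorem A

### Homogeneous polynomials

We use induction on $n$. If $n=1$ or $d=1$, then $f$ is free. If $n=2$, it is free with a basis consisting of the Euler field and $(\partial_2f)\partial_1-(\partial_1f)\partial_2$.

Let $n\ge3$ and $d\ge2$. Put $m=n-1$ and $A=K[x_1,\dots,x_n]$. The ideal $J=(\partial_1f,\dots,\partial_nf)$ contains $f$. It has height at least two, since $f$ is reduced. Let $U=\mathbb A^n\setminus V(J)$.

The gradients of the forms in $J_d$ span $\kappa(q)^n$ at every $q\in U$. Indeed, for $a=\partial_jf$, Euler's formula gives
$$\det\bigl(\partial_l(x_ka)\bigr)_{k,l}=a^{n-1}\Bigl(a+\sum_kx_k\partial_ka\Bigr)=d\,a^n.$$

Put $\varphi_1=f$ and choose $\varphi_2,\dots,\varphi_m\in J_d$ general. By Lemmas 4 and 5, the scheme defined by $I$ is $2$-reduced on $U$. Since $\operatorname{ht}J\ge2$, it follows that $\operatorname{ht}I\ge2$.

Every minimal prime $P$ of $I$ has height two, by Lemma 1. If $P$ does not contain all the $\varphi_i$, then $P\in U$, and so $IA_P=PA_P$. Thus Theorem 3 applies and gives a reduced form $\Delta$ in $n-1$ variables. By induction, $\Delta$ divides a homogeneous free divisor $h$. Then
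$$g=h(f,\varphi_2,\dots,\varphi_{n-1})$$
is a homogeneous free divisor divisible by $f$.

### The degree bound

We bound the choices in (1). The ideal $I$ has height two and is generated in degree $\rho=m(d-1)$. It therefore contains a regular sequence of two forms of degree $\rho$, and
$$\sum_P\operatorname{length}(A_P/IA_P)\cdot\deg V(P)\le\rho^2,$$
where $P$ runs over the minimal primes of $I$. In particular, we may take $N=\rho^2$.

Suppose $P$ does not contain all the $\varphi_i$. Then $W_P=V(Q_P)\subset\mathbb P^{m-1}$ is the closure of the image of the $(n-3)$-dimensional variety $V(P)\subset\mathbb P^{n-1}$ under a rational map given by forms of degree $d$. Bézout's inequality, applied to the preimage of a general linear space of complementary dimension, gives
$$\deg W_P\le d^{n-3}\deg V(P).$$

A projective variety of degree $e$ is cut out set-theoretically by the forms of degree $e$ vanishing on it, as one sees from cones over its linear projections. So we may take at most $m$ forms $b_{P,i}$, each of degree $\deg W_P$. Hence
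$$\deg\Delta\le1+(\rho^2+1)+m\rho^2d^{n-3}\le n^3d^{n-1}.$$
Since $n^3\le27^{n-2}$ for $n\ge3$, this gives $27\deg\Delta\le(27d)^{n-1}$.

Put $k_n=2(n-1)!-1$. The bound $\deg g\le(27d)^{k_n}$ is clear in the initial cases, where $g=f$. For $n\ge3$, induction gives
$$\deg g=d\deg h\le(27d)^{1+(n-1)k_{n-1}}\le(27d)^{k_n}.$$

### Arbitrary polynomials

Let $F\in R=K[x_0,\dots,x_n]$ be the homogenization of $f$. The reduced form $x_0F$ divides a homogeneous free divisor $G$.

The map $\eta\mapsto\eta(x_0)/x_0$ splits $\operatorname{Der}(-\log G)$ into the multiples of the Euler field and the submodule of fields killing $x_0$. This submodule is graded and projective, so it has a basis $\eta_1,\dots,\eta_n$. Then $\det(\eta_i(x_j))_{1\le i,j\le n}$ is a nonzero constant times $G/x_0$.

Setting $x_0=1$ gives $n$ logarithmic fields for the reduced polynomial $g=G(1,x_1,\dots,x_n)$. Their determinant is a nonzero constant times $g$. So $g$ is free, and $f$ divides $g$. ∎

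## 6. Proof of Theorem B

The image of an analytic germ need not lie in a hypersurface, even when its dimension is small. This is why Theorem 3 has a finiteness hypothesis in the local situation. To meet it, we require only two components of $\varphi$ to vanish on the singular locus of $f$.

Let $(A,\mathfrak m)$ be the power series ring. We use induction on $n$. For $n\le2$, every reduced element is free [Sa]. Units and smooth elements are also free. So assume $n\ge3$ and $f\in\mathfrak m^2$.

Let $J=(\partial_1f,\dots,\partial_nf)\subset\mathfrak m$. As is well known, $f\in\sqrt J$, because $f$ is constant along every formal arc in $V(J)$. Since $f$ is reduced, $\operatorname{ht}J\ge2$. Put
$$U=\operatorname{Spec}A\setminus V(J),\qquad U_0=\operatorname{Spec}A\setminus\{\mathfrak m\}.$$
We will use the following observation twice.

$(*)$ If $a\notin\mathfrak q$, the vectors $(\nabla b,b)$ for $b=a,x_1a,\dots,x_na$ span $\kappa(\mathfrak q)^{n+1}$.

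**Step 1: the second component.** Let $p$ be an $(n-3)\times n$ matrix of indeterminates. Let $u\in J$ be a general linear combination of the elements $\partial_jf$ and $x_k\partial_jf$. Let $\Sigma\subset\operatorname{Spec}A[p]$ be defined by the maximal minors of the matrix with rows $\nabla f$, $\nabla u$ and the rows of $p$.

By $(*)$, Lemma 5, and Lemma 4 with $S=U\times\mathbb A^{(n-3)n}$, the scheme $\Sigma$ is $2$-reduced over $U$. Since $\operatorname{ht}J\ge2$, it has codimension at least two everywhere.

Let $\Sigma'$ be the union of the irreducible components of $\Sigma$ not contained in $V(f,u)$. Then $\Sigma'\cap V(f,u)$ has codimension at least three. Therefore
$$\Xi=\bigl(\Sigma'\cap V(f,u)\bigr)\times\{0\}\subset\operatorname{Spec}A[p]\times\mathbb A^{n-3}$$
has codimension at least $n$.

**Step 2: the other components.** Let $t=(t_1,\dots,t_{n-3})$ consist of general linear combinations of the $x_j$ and $x_jx_k$. For $n=3$, both $t$ and $p$ are empty. By $(*)$, the linear map from the coefficients to $(\nabla t,t)$ has full rank at each point of $U_0$.

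Put $\varphi=(f,u,t_1,\dots,t_{n-3})$. Lemma 4 gives two conclusions.

1. The scheme defined by $I$, which is the inverse image of $\Sigma$ under $p=\nabla t$, is $2$-reduced on $U$. In particular, $\operatorname{ht}I\ge2$.
2. The inverse image of $\Xi$ under the section $(\nabla t,t)$ has codimension at least $n$ in $U_0$. It therefore has no point in $U_0$.

**Step 3: the hypotheses of Theorem 3.** Let $P$ be a minimal prime of $I$ not containing $(f,u)$. It has height two by Lemma 1, and it lies in $U$ because $f,u\in\sqrt J$. The first conclusion gives $IA_P=PA_P$.

The section $p=\nabla t$ maps $P$ into $\Sigma\setminus V(f,u)\subset\Sigma'$. As $\Sigma'$ is closed, it maps all of $V(P)$ into $\Sigma'$. Hence any prime containing $P+(f,u,t)$ lies in the inverse image of $\Xi$. By the second conclusion, such a prime equals $\mathfrak m$.

Thus $A/(P+(\varphi_1,\dots,\varphi_{n-1}))$ is finite-dimensional over $K$. By the Weierstrass finiteness theorem, $A/P$ is a finite $B$-module.

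Theorem 3 now gives a reduced power series $\Delta$ in $n-1$ variables. By induction, it divides a free divisor $h$. Then $h(\varphi)$ is a free divisor divisible by $f$. ∎

## 7. Proof of Theorem C

**The map.** Replacing $H$ by a power, assume that it is very ample. Let $Z=\operatorname{Sing}D$, which has codimension at least two in $X$. Choose $k\ge N$ such that $\mathcal I_Z\otimes H^{k-1}$ is globally generated and $L(-D)$ is very ample, where $L=H^k$.

By Bertini's theorem, there is a smooth $D'\in|L(-D)|$ that contains no component of $D$ and is transverse to $D\setminus Z$. Let $F$ be a section of $L$ defining $D+D'$. It belongs to $V=H^0(X,\mathcal I_Z\otimes L)$.

Consider the $\mathbb G_m$-bundle
$$\pi:Y=\operatorname{Spec}_X\bigoplus_{j\in\mathbb Z}L^j\longrightarrow X.$$
Sections of $L$ are functions of degree one on $Y$. Cover $X$ by finitely many affine open sets $X_\nu$ that have étale coordinates and trivialize $L$. Their preimages are the spectra of the graded rings $\mathcal O(X_\nu)[z,z^{-1}]$. These are rings of the kind considered in §3, with $n=m+1$.

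The space $V$ contains $H^0(\mathcal I_Z\otimes H^{k-1})\cdot H^0(H)$, so it generates the first-order jets of $L$ outside $Z$. In a chart, a section has the form $az$, with differential $z\,da+a\,dz$. Hence the differentials of the elements of $V$ span $\Omega_Y$ outside $\pi^{-1}Z$.

Put $\varphi_1=F$ and choose $\varphi_2,\dots,\varphi_m\in V$ general. By Lemmas 4 and 5, in every chart the scheme defined by $I$ is $2$-reduced outside $\pi^{-1}Z$. The set $\pi^{-1}Z$ has codimension at least two, and all the $\varphi_i$ vanish on it. So Theorem 3 applies in every chart. Let $\Delta\in B=K[y_1,\dots,y_m]$ be the least common multiple of the resulting forms.

**The divisor.** By Serre vanishing, choose $e\ge2$ such that
$$H^1(X,\omega_X^{-1}\otimes L^{j-1-m})=0\qquad\text{for all }j\ge e.\tag{2}$$
By Theorem A, there is a homogeneous free divisor $h$ divisible by $(\Delta\Phi_e)_{\rm red}$. We have
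$$\operatorname{Der}(-\log h)=B\varepsilon\oplus\{\eta:\eta h=0\}.$$
Choose a homogeneous basis $\eta_2,\dots,\eta_m$ of the second summand, and let $e_i$ be the degree of the coefficients of $\eta_i$. Then $\deg h=1+\sum e_i$, and $e_i\ge e$ by Lemma 2(2).

Let $E$ be the zero divisor of $h(\varphi)\in H^0(X,L^{\deg h})$. By Theorem 3, it is reduced and contains $D$.

**The splitting.** By Lemma 1, the differential $d\varphi$ gives an exact sequence of graded locally free sheaves
$$0\to\ker d\varphi\to T_Y(-\log\pi^*E)\to\mathcal O_Y\,\varepsilon(\varphi)\oplus\bigoplus_{i=2}^m\mathcal O_Y\,\eta_i(\varphi)\to0.$$
The grading field $z\,\partial/\partial z$ maps to $\varepsilon(\varphi)$. The quotient of the middle term by this field is $\pi^*T_X(-\log E)$.

A degree-preserving field sends each $\varphi_j$ to a function of degree one. Its coefficient on $\eta_i(\varphi)$ therefore has degree $1-e_i$. Dividing out the grading field and taking degree-preserving parts gives
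$$0\to\mathcal K\to T_X(-\log E)\to\bigoplus_{i=2}^mL^{1-e_i}\to0,\tag{3}$$
where $\mathcal K$ is a line bundle.

In particular, $T_X(-\log E)$ is locally free. Its determinant is $\omega_X^{-1}(-E)$, as one checks off the codimension-two set $\operatorname{Sing}E$. Taking determinants in (3) yields $\mathcal K\cong\omega_X^{-1}\otimes L^{-m}$.

The extension class of (3) lies in $\bigoplus_iH^1(X,\omega_X^{-1}\otimes L^{e_i-1-m})$, which is zero by (2). So (3) splits. Dualizing proves the theorem, with $a_1=km$ and $a_i=k(e_i-1)$ for $i\ge2$. ∎
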